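\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{mathrsfs}
\usepackage{hyperref}
\usepackage{titlesec}

\titleformat{\subsection}[runin]{\normalfont\large\bfseries}{\thesubsection}{1em}{}
\titleformat{\subsubsection}[runin]{\normalfont\large\bfseries}{\thesubsubsection}{1em}{}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{subsubsection}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\Qp}{{\mathbb Q}_p}
\newcommand{\Ql}{{\mathbb Q}_l}
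\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Qpb}{\overline{\mathbb Q}_p}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\sG}{\mathscr G}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Cent}{\mathrm{Cent}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ra}{\rightarrow}

\begin{document}

\title{A Ratner theorem for Hecke orbits in Newton strata}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Hecke orbit conjecture of Chai and Oort describes the Zariski closure of the orbit of a point of the Siegel modular variety in characteristic $p$ under the whole group $\Sp_{2g}(\A_f^p)$. We treat the orbits of every subgroup that is generated by one-parameter unipotent subgroups, with no rationality assumption on the subgroup. In every Newton stratum and for every $p$, we prove analogues of Ratner's orbit closure and equidistribution theorems: the closure is a compact family of translates of a single irreducible variety, and this variety has a dense orbit under a normal subgroup of its own monodromy group. For an ordinary point we determine the closure: it is a finite union of components of reductions of special subvarieties, whose Shimura datum is read off from the subgroup and the Frobenius of the point. As applications we obtain density theorems for one-parameter groups, for thin groups, and for diagonal orbits in products.
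\end{abstract}

\tableofcontents

\section{Introduction}

Let $p$ be a prime and $k$ an algebraic closure of $\F_p$. The moduli space $\cA_g$ of principally polarized abelian varieties over $k$ is cut into Newton strata by the isogeny class of the $p$-divisible group, and each stratum is cut into central leaves by the isomorphism class. The first question about these loci is whether they have points. For $\cA_g$ this is Manin's problem. For Shimura varieties of Hodge type, Lee \cite{Lee} settled it by producing a special point that reduces into any expected Newton stratum; see \cite{KMS}, \cite{MY} for later work. Once a point is at hand, isogenies of degree prime to $p$ produce others, and the second question is how far these spread. When all such isogenies are allowed, the Hecke orbit conjecture of Chai and Oort says that they are dense in the central leaf. This was proved by Chai \cite{Chai95} for ordinary points of $\cA_g$, by van Hoften \cite{vH} for ordinary points of Shimura varieties of Hodge type, and by D'Addezio and van Hoften \cite{DvH} in all Newton strata when $p$ is odd.

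The subject of this article is the second question when only the isogenies coming from a given \emph{subgroup} are allowed.

Let $G=\Sp_{2g}$ and $\sG=G(\A_f^p)$. For a principal congruence subgroup $K\subset\sG$ of level at least $3$, let $\cA_K$ be the Siegel modular variety of level $K$ over $k$. The group $\sG$ acts on the right on $\cA_\infty=\varprojlim\cA_K$. A \emph{one-parameter unipotent subgroup} of $\sG$ is a map $u:\Ql\ra G(\Ql)$, $t\mapsto\exp(tX)$, where $l\neq p$ and $X$ is nilpotent. Let $H\subset\sG$ be generated by any family of these, at any set of primes, and let $x\in\cA_\infty(k)$. If $x$ is supersingular, then $x\sG$ is a compact homogeneous space, and the closure of $xH$ is the subject of Ratner's theorems \cite{Ratner}, \cite{MT}. If $x$ is not supersingular, then $x\sG$ has infinite volume, and the topology of interest is the Zariski topology.

To an irreducible closed subset $Z$ of $\cA_\infty$ we attach two groups (see \S2.2 and \S3). The first is the connected unitary group $I_Z$ of the endomorphism algebra of the generic abelian variety over $Z$. It comes with a cocompact lattice $\Lambda_Z\subset I_Z(\A_f^p)$ that fixes $Z$ pointwise. The second is a subgroup $L_Z^+\subset\sG$ that preserves $Z$ and commutes with $I_Z$. It is generated by the unipotent elements of certain semisimple normal subgroups of the $l$-adic geometric monodromy groups of $Z$. Finally, let $T_x$ be the Frobenius torus of $x$, and $T^1_x$ the identity component of its symplectic part.

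\begin{thm}[Thm.~\ref{thm:closure}]\label{thm:intro1}
Let $x\in\cA_\infty(k)$, and let $H\subset\sG$ be generated by one-parameter unipotent subgroups. Then there is an irreducible closed subset $Z\ni x$ of $\cA_\infty$ with the following properties.

(1) $H\subset L_Z^+\cdot I_Z(\A_f^p)$, and $xL_Z^+$ is dense in $Z$.

(2) The Zariski closure of $xH$ is $Z\cdot\Omega$, where $\Omega$ is the closure of an orbit, in the compact homogeneous space $\Lambda_Z\backslash I_Z(\A_f^p)$, of a group generated by one-parameter unipotent subgroups.

(3) $Z$ is stable under the prime-to-$p$ quasi-isogenies in $T_x^1(\Q)$.

(4) If $H=u(\Ql)$ is a one-parameter group and $Y\subset\cA_K$ is closed of dimension less than $\dim Z$, then the proportion of $t\in l^{-n}\Z_l$ for which $xu(t)$ maps into $Y$ tends to zero.
\end{thm}

Now suppose that $x$ is ordinary. The rational homology $V_x$ of its canonical lift carries a Hodge structure $h$, and the level structure identifies $\sG$ with $\Sp(V_x)(\A_f^p)$. Let $\mathbf H$ be the smallest algebraic $\Q$-subgroup of $\GSp(V_x)$ that contains $T_x$ and satisfies $H\subset\mathbf H(\A_f^p)$. It is connected and reductive, and $X_{\mathbf H}=\mathbf H(\R)^\circ\cdot h$ is a Hermitian symmetric domain.

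\begin{thm}[Thm.~\ref{thm:ordinary}]\label{thm:intro2}
If $x$ is ordinary, every irreducible component of the closure of the image of $xH$ in $\cA_K$ is an irreducible component of the reduction of a special subvariety uniformized by $X_{\mathbf H}$. In particular this closure is of pure dimension $\dim X_{\mathbf H}$.
\end{thm}

For example, let $x$ be ordinary with Frobenius field of degree $2g$ and Galois group of the largest possible order $2^gg!$. The connected $\Q$-groups containing $T_x$ are then $T_x$, a Hilbert modular group, and $\GSp(V_x)$. So the orbit of $x$ under \emph{any} non-trivial one-parameter unipotent subgroup is dense in $\cA_K$, unless the subgroup commutes with the real multiplication of $x$.

In all non-supersingular strata, Theorem \ref{thm:intro1} shows that very small groups can have the same orbit closures as $\sG$.

\begin{cor}[Cor.~\ref{cor:dense}, Cor.~\ref{cor:joining}]
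Let $l\neq p$ and $H\subset G(\Ql)$.

(1) Let $x$ be non-supersingular. Suppose either (i) that $H$ is generated by one-parameter unipotent subgroups and lies in no proper algebraic subgroup of $G_{\Ql}$ normalized by $T_x$, or (ii) that $H$ is unbounded and Zariski dense. Then $xH$ and $x\sG$ have the same closure.

(2) Let $x_1,\dots,x_n$ be non-supersingular points, each satisfying (i). The diagonal $H$-orbit of $(x_1,\dots,x_n)$ is dense in the product of the closures of the $x_i\sG$, unless two of the abelian varieties are related by an isogeny whose matrix in the $l$-adic level structures commutes with $H$.
\end{cor}

We mention earlier work in two directions. For supersingular points, Ratner's theorems were applied to diagonal Hecke orbits by Cornut and Vatsal \cite{CV}. For other points, the proofs in \cite{Chai95}, \cite{vH}, \cite{DvH} use Chai's \emph{local stabilizer principle}: automorphisms of a point preserve the orbit closure, and so act on its formal neighborhood. Hida's density theorems for unipotent translates of CM points on products of Hilbert modular varieties \cite{Hida}, which are the closest precedent we know for the results above, use the same principle, the unipotent group being normalized by the CM torus. For a general $H$ the principle is not available, since no non-scalar automorphism of $x$ need normalize $H$. Part (3) of Theorem \ref{thm:intro1} says that the missing symmetry appears by itself. Some restriction on the set of isogenies is needed: arbitrary subsets of an isogeny class over $k$ are not expected to have special closure \cite{ST}. For isogeny classes over function fields, see \cite{LS}.

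The proof of Theorem \ref{thm:intro1} has two steps. We first show that the stabilizer in $\sG$ of an arbitrary subvariety of $\cA_\infty$ is, at each prime and up to a compact error, a reductive algebraic group. The starting point is the remark that this stabilizer normalizes the monodromy, which is used in \cite{EY} and \cite{Chai05}. We then transplant the linearization method of Dani and Margulis \cite{DM} to the Zariski topology. The part played there by the discreteness of a lattice orbit is played here by the finiteness of the number of branches of a variety at a point.

For Theorem \ref{thm:intro2} we need one more tool, namely that a subvariety which is linear in Serre--Tate coordinates lifts to a special subvariety. This was conjectured by Chai \cite{Chai03}. The analogue in characteristic zero is due to Moonen \cite{Moonen}, following Noot \cite{Noot}. Jiang proved the conjecture for products of GSpin Shimura varieties and related it to other conjectures \cite{Jiang1}, \cite{Jiang2}. We know of no published proof in the generality that we need, so we include one, by the classical method of auxiliary polynomials.

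The special fibre of a Shimura variety of Hodge type with hyperspecial level has a finite Hecke-equivariant map to a Siegel variety, so our theorems also describe the images of its orbit closures. We stress what is \emph{not} proved. Outside the ordinary stratum, Theorem \ref{thm:intro1} describes $Z$ through its own monodromy, and we do not identify $Z$ with a central leaf of a smaller Shimura variety.

This article is organized as follows. Section 2 collects facts on $\cA_\infty$ and on monodromy groups. Section 3 determines the stabilizer of a subvariety. In Section 4 we prove Theorem \ref{thm:intro1} and its corollaries. Section 5 treats the ordinary stratum, using an estimate for canonical lifts that is proved in the appendix.

\medskip
\textbf{Notations}

We regard $\Qb$ as a subfield of $\C$, fix an embedding $\Qb\hookrightarrow\Qpb$, and take for $k$ the residue field of $\Qpb$. The reductions of the numbers $e^{2\pi i/N}$ trivialize the prime-to-$p$ roots of unity in $k$. The letter $l$ always denotes a prime other than $p$. For a semisimple group $M$ over $\Ql$, $M^+$ is the subgroup of $M(\Ql)$ generated by the unipotent elements. It is generated by divisible groups, so it has no proper subgroup of finite index. Identity components are marked by ${}^\circ$.

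\section{The Hecke tower and its monodromy groups}

\subsection{Preliminaries}
Let $V$ be the standard symplectic $\Q$-space of dimension $2g$, so that $G=\Sp(V)$.

\subsubsection{}
A geometric point of $\cA_\infty$ is a triple $(A,\lambda,\eta)$. Here $A$ is an abelian variety up to prime-to-$p$ isogeny, $\lambda$ is a polarization of degree prime to $p$, and $\eta$ is a symplectic isomorphism from $V\otimes\A_f^p$ to the rational prime-to-$p$ Tate module of $A$. An element $\gamma\in\sG$ replaces $\eta$ by $\eta\gamma$. The letter $K$ always denotes a principal congruence subgroup of level $N\geq3$ prime to $p$, and we write $K=K_l\times K^l$. The projection $\pi_K:\cA_\infty\ra\cA_K$ is a pro-(finite \'etale) $K$-torsor.

\subsubsection{}
The maps $\pi_K$ are closed, and a closed set $S\subset\cA_\infty$ is the intersection of the preimages of the sets $S_K:=\pi_K(S)$. The number $\dim S:=\dim S_K$ does not depend on $K$, and is unchanged when $S$ is translated by $\sG$. By a \emph{subvariety} of $\cA_\infty$ we mean an irreducible closed subset. If $Z$ is a subvariety, the irreducible components of $\pi_K^{-1}(Z_K)$ are the translates of $Z$ by the elements of $K$.

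\begin{lem}\label{lem:top}
(1) If $S\subset\cA_\infty$ is closed and $C\subset\sG$ is compact and non-empty, then $SC$ is closed and $\dim SC=\dim S$.

(2) Let $Y\subset\cA_K$ be closed and reduced. There is a number $b(Y)$ such that each point $w$ of $\cA_\infty$ lies on at most $b(Y)$ irreducible components of $\pi_K^{-1}(Y)$. If $\pi_K(w)$ is a smooth point of $Y$, then $w$ lies on only one.
\end{lem}

\textsc{Proof.} (1) The set $\pi_K(SC)$ is a finite union of sets $(Sc)_K$, so it is closed of dimension $\dim S$. Let $z$ be in the closure of $SC$. For each $K$ the set $\{c\in C: z\in ScK\}$ is closed and non-empty. These sets have a common element $c$, and then $z\in Sc$.

(2) The local ring of $\pi_K^{-1}(Y)$ at $w$ has the same strict henselization as that of $Y$ at $\pi_K(w)$. So the number of its minimal primes is at most the number of geometric points of the normalization of $Y$ over $\pi_K(w)$. $\qed$

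\subsection{Monodromy groups}
Throughout, level structures are used to view endomorphisms and Galois elements as matrices.

\subsubsection{}
Let $x=(A_x,\lambda,\eta)\in\cA_\infty(k)$. The \emph{Frobenius torus} $T_x$ is the identity component of the Zariski closure, in the unit group of $\End(A_x)_\Q$, of the group generated by the Frobenius of a model over a finite field. It is a $\Q$-torus containing the scalars, and $T_x=\Gm\cdot T_x^1$, where $T_x^1$ is the identity component of the subgroup preserving $\lambda$. The group $T^1_x(\R)$ is compact, and $T^1_x$ is trivial if and only if $x$ is supersingular. We write $T^1_x(\Z_{(p)})$ for the group of prime-to-$p$ quasi-isogenies in $T^1_x(\Q)$. It is a subgroup of $\sG$ that fixes $x$.

\subsubsection{}
Let $Z$ be a subvariety of $\cA_\infty$, with geometric generic point $(B,\lambda,\eta)$. Put
\[ \Gamma_Z=\{\gamma\in\sG: Z\gamma=Z\}. \]
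Choose $K$ and a model of $Z_K$ over a finite field, with function field $\kappa$. The function field $k(Z)$ is Galois over $\kappa$, and the action on the Tate module gives
\[ \rho=(\rho_l):\Gal(k(Z)/\kappa)\ra\GSp(V)(\A_f^p). \]
The image $\Pi$ of $\Gal(k(Z)/k\kappa)$ is the stabilizer in $K$ of the generic point of $Z$. Thus $\Gamma_Z\cap K=\Pi$, and $\Gamma_Z$ is closed in $\sG$. Let $\widetilde M_l$ and $M_l$ be the identity components of the Zariski closures of the image of $\rho_l$ and of the projection $\Pi_l$ of $\Pi$. They do not depend on the choices made. We use the following known results.

\begin{thm}\label{thm:known}
(1) (Deligne \cite{Deligne}.) $M_l$ is semisimple.

(2) (Tate, Zarhin, Mori; see \cite{Zarhin}.) $\widetilde M_l$ is reductive, and its commutant in $\End(V_{\Ql})$ is $\End(B)\otimes\Ql$.

(3) (\cite{Chin}, \cite{DAd}.) The dimension of $M_l$ does not depend on $l$.
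\end{thm}

As $\widetilde M_l/M_l$ is commutative, $\widetilde M_l=M_l\cdot C_l$, where $C_l$ is the connected center of $\widetilde M_l$. Part (3) is used only in \S4.3.

\subsubsection{}
Let $I_Z$ be the identity component of the $\Q$-group of elements of $\End(B)_\Q$ preserving $\lambda$. It is reductive, $I_Z(\R)$ is compact, and $(I_Z)_{\Ql}=\Cent_G(\widetilde M_l)^\circ$. Let $\Lambda_Z$ be the group of prime-to-$p$ quasi-isogenies in $I_Z(\Q)$. Since $I_Z(\Q)\backslash I_Z(\A)$ is compact \cite[Ch.~5]{PR}, $\Lambda_Z$ is a cocompact lattice in $I_Z(\A_f^p)$. It fixes the geometric generic point of $Z$, hence acts trivially on $Z$.

\begin{lem}\label{lem:mono}
(1) $\Pi_l$ contains an open subgroup of $M_l(\Ql)$.

(2) If $x\in Z(k)$, then $(T_x)_{\Ql}\subset\widetilde M_l$.
\end{lem}

\textsc{Proof.} (1) The Lie algebra of the compact $l$-adic group $\Pi_l$ is normalized by $\Pi_l$, so it is an ideal of $\mathrm{Lie}\,M_l$. If it were proper, $\Pi_l\cap M_l(\Ql)$ would have finite image in a non-trivial quotient of $M_l$, contrary to its Zariski density.

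(2) Choose a point of the normalization of $Z$ above $x$. Its decomposition group in $\Gal(k(Z)/\kappa)$ contains an element that acts as a power of the Frobenius of $A_x$, read in the level structure of $x$. $\qed$

\section{The stabilizer of a subvariety}

In this section we fix a subvariety $Z$ of $\cA_\infty$, a level $K$ and a prime $l$. We put
\[ \sG_l=G(\Ql)\times K^l,\qquad \Gamma=\Gamma_Z\cap\sG_l,\qquad I=(I_Z)_{\Ql}. \]
The $l$-component of $\gamma\in\sG$ is written $\gamma_l$.

\subsection{An upper bound}
Let $N\subset G_{\Ql}$ be the subgroup of elements that normalize $M_l$ and centralize $C_l$. A connected group of automorphisms of $M_l$ is inner, so $N^\circ=M_l\cdot I$. The two factors commute and have finite intersection.

\begin{lem}\label{lem:normal}
For every $\gamma\in\Gamma_Z$, we have $\gamma_l\in N(\Ql)$.
\end{lem}

\textsc{Proof.} The element $\gamma$ induces a $k$-automorphism $\theta$ of $k(Z)$, together with a quasi-isogeny between $\theta^*B$ and $B$ that matches $\theta^*\eta$ with $\eta\gamma$. The field $\kappa\cdot\theta(\kappa)$ is finite over both $\kappa$ and $\theta(\kappa)$, and the quasi-isogeny is defined over a finite extension of it. Hence, after replacing $\theta$ by its inverse if necessary, for all $\sigma$ in an open subgroup of $\Gal(k(Z)/\kappa)$ we have $\theta\sigma\theta^{-1}\in\Gal(k(Z)/\kappa)$ and
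\[ \rho(\theta\sigma\theta^{-1})=\gamma\rho(\sigma)\gamma^{-1}. \]
So $\gamma_l$ normalizes $\widetilde M_l$, and therefore also $M_l$ and $C_l$. The commutator $\theta\sigma\theta^{-1}\sigma^{-1}$ acts trivially on $k$, so $\gamma\rho(\sigma)\gamma^{-1}\rho(\sigma)^{-1}\in\Pi$. Thus the morphism
\[ \widetilde M_l\ra\widetilde M_l/M_l,\qquad m\mapsto\gamma_lm\gamma_l^{-1}m^{-1}, \]
takes finitely many values on a Zariski dense set, and is trivial by connectedness. Since $C_l\ra\widetilde M_l/M_l$ is an isogeny, $\gamma_l$ centralizes $C_l$. $\qed$

\subsection{The stabilizer up to a compact set}
We now single out the factors of the monodromy group that act on $Z$.

\begin{defn}
Let $L_l=L_{Z,l}$ be the product of those isotropic almost $\Ql$-simple factors $M'$ of $M_l$ for which $M'^+\subset\Gamma_Z$. Let $L_Z^+\subset\Gamma_Z$ be the group generated by the $L_l^+$ for all $l\neq p$.
\end{defn}

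The group $L_lI$ is reductive, and $L_Z^+$ commutes with $I_Z(\A_f^p)$. When $Z$ is replaced by $Z\gamma$, all the groups attached to it are replaced by their conjugates $\gamma^{-1}(\cdot)\gamma$.

\begin{prop}\label{prop:stab}
There are a finite-dimensional normed $\Ql$-vector space $E$ with an algebraic right action of $G_{\Ql}$, and a vector $v\in E$ with stabilizer $L_lI$, such that:

(1) the set $\{v\gamma_l:\gamma\in\Gamma\}$ is bounded;

(2) for every $r>0$, the set $\{a\in\sG_l:\|va_l\|\leq r\}$ is contained in finitely many double cosets $\Gamma aK$.
\end{prop}

\textsc{Proof.} Since $L_lI$ is reductive, the variety $L_lI\backslash G$ is affine. So it is the closed orbit of a vector $v$ in some representation $E$. The orbits of $G(\Ql)$ on its rational points are open and closed, so the map $(L_lI)(\Ql)\backslash G(\Ql)\ra E$ is proper.

(2) The group $L_l^+I(\Ql)$ has finite index in $(L_lI)(\Ql)$. We have $L_l^+\subset\Gamma$, and the projection of $\Lambda_Z\cap\sG_l\subset\Gamma$ is cocompact in $I(\Ql)$. Hence the set in (2) is contained in $\Gamma C$ for a compact set $C\subset\sG_l$.

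(1) By Lemma \ref{lem:normal}, the subgroup $\Gamma^\circ=\{\gamma\in\Gamma:\gamma_l\in N^\circ(\Ql)\}$ has finite index in $\Gamma$. Let $M'$ be an almost simple factor of $M_l$. We claim:
\begin{quote}
if the image of $\Gamma^\circ$ in $M'^{\mathrm{ad}}(\Ql)$ is unbounded, then $M'\subset L_l$.
\end{quote}
Under this assumption $M'$ is isotropic. We use two theorems of Tits: a non-compact open subgroup of $M'(\Ql)$ contains $M'^+$, and $M'^+$ is simple modulo its center (see \cite{Prasad}). Let $O$ be the intersection of $M'(\Ql)$ with the projection of $\Gamma$ to $G(\Ql)$. It is open by Lemma \ref{lem:mono}. Its normalizer in $M'^{\mathrm{ad}}(\Ql)$ is open and unbounded, so $O$ is normalized by $M'^+$. Then $O\cap M'^+$ is an infinite normal subgroup of $M'^+$, whence $M'^+\subset O$.

Thus $\Gamma_1=\{\gamma\in\Gamma:\gamma_l\in M'^+\}$ surjects onto $M'^+$. For every open subgroup $K'$ of $K^l$, the subgroup $\Gamma_1\cap(G(\Ql)\times K')$ has finite index in $\Gamma_1$, so it still surjects onto $M'^+$. Hence $M'^+\subset\Gamma K'$ for all $K'$. As $\Gamma$ is closed, $M'^+\subset\Gamma$. This proves the claim.

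The map from $N^\circ/L_lI$ to the product of the groups $M'^{\mathrm{ad}}$ with $M'\not\subset L_l$ is an isogeny. By the claim, $\Gamma^\circ$ has bounded image in $(N^\circ/L_lI)(\Ql)$. So the orbit of $v$ under $\Gamma^\circ$ is bounded, and so is its orbit under $\Gamma$. $\qed$

\section{Closures of unipotent orbits}

\subsection{One-parameter subgroups}
Let $\vol$ be a Haar measure on $\Ql$, and put $B_n=l^{-n}\Z_l$. We need one elementary lemma and one theorem from homogeneous dynamics.

\begin{lem}\label{lem:poly}
Let $E$ be a finite-dimensional normed $\Ql$-vector space and $D\geq1$. There is a constant $c$ such that, for every polynomial map $P:\Ql\ra E$ of degree at most $D$, every ball $B$, and all $0<r_0<r<\sup_B\|P\|$,
\[ \vol\{t\in B:\|P(t)\|\leq r_0\}\ \leq\ c\,(r_0/r)^{1/D}\ \vol\{t\in B:\|P(t)\|\leq r\}. \]
\end{lem}

\textsc{Proof.} By Lagrange interpolation (cf.~\cite[\S2]{KT}), there is a constant $c'$ such that $\vol\{t\in B':\|P(t)\|\leq r_0\}\leq c'(r_0/r)^{1/D}\vol(B')$ for every ball $B'$ with $\sup_{B'}\|P\|>r$. The set $\{t\in B:\|P(t)\|\leq r\}$ is compact, open and different from $B$. It is the disjoint union of the maximal balls contained in it. Each of these lies in a ball $B'\subset B$ of $l$ times its volume, with $\sup_{B'}\|P\|>r$. Summing gives the lemma with $c=lc'$. $\qed$

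\begin{thm}[Ratner \cite{Ratner}; see also \cite{Tomanov}]\label{thm:ratner}
Let $I$ be a reductive group over $\Ql$, $\Delta$ a lattice in $I(\Ql)$, and $i:\Ql\ra I(\Ql)$ a one-parameter unipotent subgroup. The images under $t\mapsto\Delta i(t)$ of the Haar probability measures of the $B_n$ converge to a probability measure on $\Delta\backslash I(\Ql)$, whose support is the closure of the orbit.
\end{thm}

\subsubsection{}\label{sssec:heavy}
Fix a subvariety $W$ of $\cA_\infty$ and a one-parameter unipotent subgroup $u:\Ql\ra G(\Ql)$. The irreducible set $(Wu(t))_K$ is a locally constant function of $t$. For a closed set $Y\subset\cA_K$, put
\[ d_n(Y)=\vol\{t\in B_n:(Wu(t))_K\subset Y\}\,/\,\vol(B_n). \]
Call $Y$ \emph{heavy} if $\limsup d_n(Y)>0$. The set $\cA_K$ is heavy, and a heavy set has a heavy irreducible component. Let $e$ be the least dimension of a heavy set. Images and preimages of heavy sets under a change of level are heavy, so $e$ does not depend on $K$.

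\begin{prop}\label{prop:onepar}
There is a subvariety $Z$ of dimension $e$ such that
\[ W\subset Z\subset\overline{Wu(\Ql)}\qquad\text{and}\qquad u(t)=m(t)\,i(t), \]
where $m$ and $i$ are (possibly trivial) one-parameter unipotent subgroups of $L_{Z,l}$ and of $(I_Z)_{\Ql}$.
\end{prop}

\textsc{Proof.} The proof has three steps.

\textbf{Step 1.} Choose an irreducible heavy set $Y\subset\cA_K$ of dimension $e$, and a subvariety $Z_0$ with $(Z_0)_K=Y$. Let $\Gamma$, $E$ and $v$ be given by Proposition \ref{prop:stab} for $Z_0$. By part (1) of that proposition, there is $r_0>0$ such that $\|va_l\|\leq r_0$ for all $a\in\Gamma K$.

Let $\mathcal D$ be the set of subvarieties that contain $W$ and are of the form $Z_0a$ with $a\in\sG_l$. For each $\xi\in\mathcal D$ choose $a^\xi\in\sG_l$ with $\xi=Z_0a^\xi$, and put
\[ P_\xi(t)=v\,a^\xi_l\,u(t). \]
These are polynomial maps, of degree bounded by some $D\geq 1$ independent of $\xi$. If $(Wu(t))_K\subset Y$, then $Wu(t)\subset Z_0a$ for some $a\in K$. So $\xi=Z_0au(t)^{-1}$ belongs to $\mathcal D$, and $a^\xi u(t)\in\Gamma K$. Therefore
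\begin{equation}\label{eq:cover}
(Wu(t))_K\subset Y\quad\Longrightarrow\quad\|P_\xi(t)\|\leq r_0\ \text{ for some }\xi\in\mathcal D.
\end{equation}

For $r>r_0$, let $Y_r$ be the union of the sets $(Z_0a)_K$ with $a\in\sG_l$ and $\|va_l\|\leq r$. By Proposition \ref{prop:stab} (2) this union is finite, so $Y_r$ is closed of pure dimension $e$. Let $N_r(t)$ be the number of $\xi\in\mathcal D$ with $\|P_\xi(t)\|\leq r$. For each such $\xi$, the subvariety $\xi u(t)$ is an irreducible component of $\pi_K^{-1}(Y_r)$ containing $Wu(t)$. Apply Lemma \ref{lem:top} (2) to the generic point of $Wu(t)$. We get $N_r(t)\leq b(Y_r)$ for all $t$, and $N_r(t)\leq1$ unless $(Wu(t))_K$ lies in the singular locus of $Y_r$. That locus has dimension less than $e$, so it is not heavy. Hence
\begin{equation}\label{eq:overlap}
\limsup_{n\ra\infty}\ \frac1{\vol(B_n)}\int_{B_n}N_r(t)\,dt\ \leq\ 1.
\end{equation}

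\textbf{Step 2.} We claim that some $P_\xi$ is constant. Suppose not, and fix $r>r_0$. At most $b(Y_r)$ elements $\xi$ satisfy $\|P_\xi(0)\|\leq r$, and each $P_\xi$ is unbounded. So for $n$ large we have $\sup_{B_n}\|P_\xi\|>r$ for \emph{all} $\xi\in\mathcal D$. By (\ref{eq:cover}) and Lemma \ref{lem:poly},
\[ d_n(Y)\,\vol(B_n)\ \leq\ \sum_\xi\vol\{t\in B_n:\|P_\xi(t)\|\leq r_0\}\ \leq\ c\,(r_0/r)^{1/D}\int_{B_n}N_r(t)\,dt. \]
(For the first inequality, note that the sets being summed form an open cover of a compact set.) By (\ref{eq:overlap}), $\limsup d_n(Y)\leq c(r_0/r)^{1/D}$. Since $r$ is arbitrary, $Y$ is not heavy. This contradiction proves the claim.

Take $Z=\xi$ with $P_\xi$ constant. Then $W\subset Z$ and $\dim Z=e$. The group $u(\Ql)$ fixes the vector $va_l^\xi$, whose stabilizer is $L_{Z,l}I_Z$. Splitting the nilpotent generator of $u$ along $\mathrm{Lie}\,L_{Z,l}\oplus\mathrm{Lie}\,(I_Z)_{\Ql}$ gives $u(t)=m(t)i(t)$.

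\textbf{Step 3.} It remains to show that $Z$ lies in $S=\overline{Wu(\Ql)}$. Since $m(t)\in\Gamma_Z$, we have $Wu(t)\subset Zi(t)$. Let $K$ now be an arbitrary level. Apply Theorem \ref{thm:ratner} to the projection $\Delta$ of $\Lambda_Z\cap(G(\Ql)\times K^l)$. The identity coset lies in the support of the limit measure. So the proportion of $t\in B_n$ with $i(t)\in\Lambda_ZK$ has a positive lower limit. For these $t$ we have $(Wu(t))_K\subset Z_K\cap S_K$. Thus $Z_K\cap S_K$ is heavy, and has dimension at least $e$. As $Z_K$ is irreducible of dimension $e$, we get $Z_K\subset S_K$. This holds for every $K$, so $Z\subset S$. $\qed$

\subsection{Proof of the orbit closure theorem}
The general case follows by applying Proposition \ref{prop:onepar} to a largest subvariety through $x$.

\begin{thm}\label{thm:closure}
Let $x\in\cA_\infty(k)$, and let $H\subset\sG$ be generated by one-parameter unipotent subgroups. There is a subvariety $Z\ni x$ such that:

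(1) $H\subset L_Z^+\cdot I_Z(\A_f^p)$ and $Z=\overline{xL_Z^+}$;

(2) $\overline{xH}=Z\cdot\Omega$, where $\Omega$ is the closure in $\Lambda_Z\backslash I_Z(\A_f^p)$ of the image of a subgroup $H_I$ generated by one-parameter unipotent subgroups;

(3) $T^1_x(\Z_{(p)})\subset\Gamma_Z$;

(4) if $H=u(\Ql)$, and $Y\subset\cA_K$ is closed with $\dim Y<\dim Z$, then
\[ \vol\{t\in B_n:\pi_K(xu(t))\in Y\}\,/\,\vol(B_n)\longrightarrow0. \]
\end{thm}

\textsc{Proof.} Among the subvarieties $Z$ with $x\in Z\subset\overline{xH}$, choose one of largest dimension. Let $u$ be one of the one-parameter groups generating $H$. Proposition \ref{prop:onepar}, applied to $W=Z$, gives a subvariety between $Z$ and $\overline{xH}$, which must be $Z$ itself. So $u=m\cdot i$, with $m$ in $L_{Z,l}$ and $i$ in $I_Z$. Let $H_I$ be generated by the groups $i(\Ql)$ obtained in this way. Since $L_Z^+$ commutes with $I_Z(\A_f^p)$, we have $L_Z^+H=L_Z^+H_I$. This gives the inclusion in (1), and also $ZH=ZH_I$.

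(2) The group $\Lambda_Z$ preserves $Z$ and $\Omega$ is compact. So $Z\Omega$ makes sense, and by Lemma \ref{lem:top} it is closed of dimension $\dim Z$. It contains $xH$. Conversely, let $a\in I_Z(\A_f^p)$ represent a point of $\Omega$. For every $K$ we have $a\in\Lambda_ZH_IK$, so $(Za)_K=(Z\gamma)_K$ for some $\gamma\in H$. Hence $Za\subset\overline{xH}$.

(1) Put $Z'=\overline{xL_Z^+}\subset Z$, and write $I_Z(\A_f^p)=\Lambda_ZC$ with $C$ compact. The group $\Lambda_Z$ acts trivially on $Z$, so $xH\subset xL_Z^+\Lambda_ZC\subset Z'C$. By Lemma \ref{lem:top}, $\dim Z\leq\dim\overline{xH}\leq\dim Z'$. Hence $Z'_K=Z_K$ for all $K$, that is, $Z'=Z$.

(3) An element $\tau\in T^1_x(\Z_{(p)})$ fixes $x$. By Lemma \ref{lem:mono} (2) it normalizes every almost simple factor of every $M_l$, hence it normalizes $L_Z^+$. So $xL_Z^+\tau=xL_Z^+$, and $Z\tau=Z$ by (1).

(4) Apply Proposition \ref{prop:onepar} to $W=\{x\}$. It gives a subvariety $Z_1\ni x$ of dimension $e$ with $xH\subset Z_1\cdot I_{Z_1}(\A_f^p)$, and the latter set is closed of dimension $e$. So $\dim Z\leq e$, and $Y$ is not heavy. $\qed$

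\begin{rem}
(1) At each finite level the closure is equidimensional, and its components are the images of finitely many translates of $Z$.

(2) The torus $T_x$ normalizes $L_{Z,l}$ and centralizes $I_Z$. So the dimension of the closure does not grow if we add to $H$ all the $T_x(\Ql)$-conjugates of its one-parameter subgroups.

(3) If $x$ is supersingular, then $Z=\{x\}$ and $I_Z$ is an inner form of $G$, and nothing is added to Ratner's theorems.
\end{rem}

\subsection{Dense orbits}
We first pass from one prime to all primes.

\begin{lem}\label{lem:allprimes}
A subvariety $Z$ that is stable under $G(\Ql)$ for one $l$ is stable under $\sG$.
\end{lem}

\textsc{Proof.} We have $K_l\subset\Pi$, so $M_l=G$. By Theorem \ref{thm:known} (3), $M_{l'}=G$ for every $l'\neq p$. Fix $l'$. By Lemma \ref{lem:mono}, $\Pi_{l'}$ contains elements close to $1$ that have distinct eigenvalues, all in $\Q_{l'}$. This is an open condition. By Chebotarev's theorem, the set of $y\in Z(k)$ for which $T_y^1$ is non-trivial and split over $\Q_{l'}$ is therefore dense in $Z$.

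For such a point $y$, let $Z_y\subset Z$ be given by Theorem \ref{thm:closure} for $y$ and $H=G(\Ql)$. Then $L_{Z_y,l}I_{Z_y}=G$. The group $I_{Z_y}$ centralizes $T_y^1$, so it is not $G$. As $G$ is almost simple, $L_{Z_y,l}=G$ and $I_{Z_y}=1$. Now $\Gamma_{Z_y}$ contains $T_y^1(\Z_{(p)})\cap\sG_{l'}$, whose projection is cocompact in the non-compact group $T^1_y(\Q_{l'})$. If $L_{Z_y,l'}$ were trivial, this would contradict Proposition \ref{prop:stab} (1), because the orbit map of $v$ is then proper on $G(\Q_{l'})$. So $L_{Z_y,l'}$ is a non-trivial normal subgroup of the $l'$-adic monodromy group of $Z_y$, which is $G$ by Theorem \ref{thm:known} (3). Thus $Z_y$ is stable under $G(\Q_{l'})$.

The union of the $Z_y$ is dense in $Z$, so $G(\Q_{l'})\subset\Gamma_Z$. This holds for every $l'$, and $\Gamma_Z$ is closed, so $\Gamma_Z=\sG$. $\qed$

\begin{cor}\label{cor:dense}
Let $x\in\cA_\infty(k)$ be non-supersingular, and let $H\subset G(\Ql)$ be a subgroup satisfying one of the following:

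(i) $H$ is generated by one-parameter unipotent subgroups, and lies in no proper algebraic subgroup of $G_{\Ql}$ normalized by $T_x$;

(ii) $H$ is unbounded and Zariski dense.

Then $\overline{xH}=\overline{x\sG}$.
\end{cor}

\textsc{Proof.} It suffices to find a subvariety $Z\subset\overline{xH}$ that meets $x\sG$ and satisfies $L_{Z,l}I_Z=G$. Indeed, $I_Z$ then centralizes a non-central torus by Lemma \ref{lem:mono} (2). So $L_{Z,l}=G$, and $Z$ is $\sG$-stable by Lemma \ref{lem:allprimes}.

In case (i), take the subvariety of Theorem \ref{thm:closure}. The group $L_{Z,l}I_Z$ contains $H$ and is normalized by $T_x$, so it is $G$.

In case (ii), take a subvariety $Z\subset\overline{xH}$ of largest dimension. Then $Z_K$ is an irreducible component of the closure of $\pi_K(xH)$, so $Z$ meets $xHK$. The same holds for $Z\gamma$ with $\gamma\in H$, so there are only finitely many sets $(Z\gamma)_K$. In the notation of Proposition \ref{prop:stab}, $H$ is thus contained in finitely many double cosets $\Gamma aK$, and $vH$ is bounded. The vectors of $E$ with bounded $H$-orbit form a subspace $E'$, which is $G$-stable because $H$ is Zariski dense. The image of $H$ in $\mathrm{GL}(E')$ is bounded. Since $G$ is almost simple and $H$ is unbounded, $G$ acts trivially on $E'$. So the stabilizer of $v$ is $G$. $\qed$

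\begin{cor}\label{cor:joining}
Let $x_j=(A_j,\lambda_j,\eta_j)$, $1\leq j\leq n$, be non-supersingular points, and let $H\subset G(\Ql)$ satisfy condition (i) for each of them. Suppose that for $i\neq j$ there is no isogeny $f:A_i\ra A_j$ such that $\eta_{j,l}^{-1}f\eta_{i,l}$ commutes with $H$. Then $\{(x_1\gamma,\dots,x_n\gamma):\gamma\in H\}$ is dense in $\prod_j\overline{x_j\sG}$.
\end{cor}

\textsc{Proof.} Taking products of abelian varieties maps $\cA_\infty^n$ homeomorphically onto a closed subset of the tower of genus $ng$. Apply Theorem \ref{thm:closure} there, to the product point $x$ and the diagonal copy of $H$. The generic abelian variety over $Z$ is a product $\prod B_j$, compatibly with the level structure, so $L_l\subset M_l\subset G^n$. Put $I'=(I_Z\cap G^n)^\circ$, over $\Ql$.

The group $L_lI'$ contains $H$ and is normalized by $T_x$. By (i), it surjects onto each factor $G$. The $j$-th projection of $I'$ is then normal in $G$ and centralizes $T_{x_j}$, so it is trivial. Hence $H\subset L_l$, and $L_l$ surjects onto each factor.

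Suppose that $M_l\neq G^n$. By Goursat's lemma, the projection of $\mathrm{Lie}\,M_l$ to some pair of factors $(i,j)$ is the graph of an automorphism of $\mathrm{Lie}\,G$. This automorphism is conjugation by some $c\in\GSp(V)(\Ql)$, and $c$ commutes with $H$. The element $c$ spans the space of $M_l$-equivariant maps from the $i$-th copy of $V_{\Ql}$ to the $j$-th. The torus $C_l$ acts on these two copies by scalar characters with the same square, hence by the same character. So $c$ is $\widetilde M_l$-equivariant. By Theorem \ref{thm:known} (2), a multiple of $c$ is an isogeny $B_i\ra B_j$. It extends over the normalization of $Z$, and specializes to an isogeny $A_i\ra A_j$ with the same matrix. This was excluded.

So $M_l=G^n$, and its normal subgroup $L_l$ is $G^n$ as well. Thus the closure of the diagonal orbit contains $\prod_j x_jG(\Ql)$, and we conclude by Corollary \ref{cor:dense}. $\qed$

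\section{Orbit closures in the ordinary stratum}

\subsection{Serre--Tate theory}
Our reference for this subsection is \cite{Katz}. Let $x$ be an ordinary point of $\cA_K(k)$, and let $x^{\can}$ be its canonical lift. It is a CM point, so it is defined over $\Qb$.

\subsubsection{}\label{sssec:MT}
The endomorphisms of $A_x$ lift to $A_x^{\can}$. The Lie algebra of $A_x^{\can}$ is the part of its homology on which the eigenvalues of Frobenius have positive $p$-adic valuation. So the Hodge cocharacter $\mu$ is a multiple of the rational cocharacter of $T_x$ given by these valuations. In particular the Mumford--Tate group of $A_x^{\can}$ is contained in $T_x$. By the theory of complex multiplication, there is a number field $F$ over which $x^{\can}$ is defined and such that $\Gal(\Qb/F)$ acts on the $p$-adic Tate module $\mathbb T$ of $A_x^{\can}$ through $T_x(\Qp)$.

\subsubsection{}\label{sssec:ST}
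Write $\mathbb T=\mathbb T'\oplus\mathbb T''$ for the decomposition into multiplicative and \'etale parts. The deformation space of $x$ over $W(k)$ is a formal torus $\mathfrak T$ with origin $x^{\can}$. Its Tate module is the symmetric part of $\Hom(\mathbb T'',\mathbb T')$, on which the automorphisms of the polarized $p$-divisible group act by conjugation. The $p^r$-torsion point defined by an element $s$ of this Tate module is the abelian variety that is $p$-power isogenous to $A_x^{\can}$ and has Tate module $(1+p^{-r}s)\mathbb T$, for a suitable sign convention. The cocharacter $a\mapsto\mu(a)^2a^{-1}$ of $T_x^1$ acts on the Tate module of $\mathfrak T$ through a non-trivial scalar character.

\subsubsection{}\label{sssec:can}
Let $U=\mathrm{Spec}\,R$ be an affine open subscheme, with ordinary special fibre, of the Siegel moduli scheme of level $N$ over $\Z_{(p)}$. Dividing by the multiplicative part of the $p$-torsion defines a lift $\varphi$ of Frobenius on the $p$-adic completion $\widehat R$. If $P$ is a perfect $\F_p$-algebra, every map $R\ra P$ has a unique lift
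\[ \widehat R\ra W(P),\qquad f\mapsto f^{\can}, \]
that carries $\varphi$ to the Frobenius $\sigma$ of $W(P)$. This is functorial in $P$, and for $P=k$ it is the canonical lift. In Serre--Tate coordinates, $\varphi$ is the $p$-th power map.

If $P$ is the perfection of the coordinate ring of an irreducible affine variety $Y$ over $U$, then $f^{\can}=0$ if and only if $f$ vanishes at the canonical lifts of all points of $Y(k)$. This condition does not change when $Y$ is replaced by a dense affine open subset. For an irreducible closed $Y\subset\cA_K$ that meets the ordinary locus, let $Y^{\can}$ be the Zariski closure, in the Siegel variety over $\Qb$, of the canonical lifts of the ordinary points of $Y(k)$. By what we have just said, it can be computed on any dense open subset of $Y$. The reduction of $Y^{\can}$ contains $Y$, so $\dim Y^{\can}\geq\dim Y$.

\subsection{Algebraization of linear branches}
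The next statement is the form of Chai's Tate-linear conjecture \cite{Chai03} that we need.

\begin{prop}\label{prop:TL}
Let $Y_1\subset\cA_K$ be irreducible and closed, of dimension $e$, and let $x\in Y_1(k)$ be ordinary. Suppose that some formal branch of $Y_1$ at $x$ is the special fibre of a formal subtorus $\mathfrak S\subset\mathfrak T$, whose rational Tate module is stable under $T_x$. Then $Y_1^{\can}$ is an irreducible special subvariety of dimension $e$.
\end{prop}

\textsc{Proof.} We may assume $e\geq1$. The normalization of $Y_1$ is smooth at the point given by the branch, which we call $x$ again. Choose $U=\mathrm{Spec}\,R$ as in (\ref{sssec:can}) containing $x$, with generators $z_1,\dots,z_m$ of $R$. Choose a smooth affine neighborhood $Y$ of $x$ in the normalization that maps into $U$. We regard $Y$ as a variety over a finite field $\F_q$. Let $\overline Y$ be a normal projective compactification, with an effective ample divisor $D$ supported on $\overline Y\setminus Y$. Let $P$ be the perfection of $\cO(Y)$. Below, $c_1,c_2,\dots$ are positive constants depending only on these data.

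\textbf{Step 1: leading coefficients.} Write $\cO(\mathfrak S)=W(k)[[t_1,\dots,t_e]]$, where the $1+t_j$ form a basis of characters. The completed local ring of $Y_k$ at $x$ is $k[[t]]$. Let $\widehat P$ be the completion of its perfection. The map $\cO(\mathfrak S)\ra W(\widehat P)$ with $1+t_j\mapsto[1+t_j]$ is compatible with Frobenius. By uniqueness, it sends $f|_{\mathfrak S}$ to the image of $f^{\can}$. Both it and $W(P)\ra W(\widehat P)$ are injective modulo $p$. So $f^{\can}$ and $f|_{\mathfrak S}$ are divisible by the same powers of $p$.

If $p^n$ divides them, they have the same coefficient $\phi=p^{-n}f^{\can}\bmod p$, which thus lies in $P\cap k[[t]]$. A function on the smooth variety $Y$ that is a $p$-th power in $k[[t]]$ has zero differential, so it is a $p$-th power in $\cO(Y)$. It follows that $P\cap k[[t]]=\cO(Y)$. Together with Lemma \ref{lem:growth}, this gives:
\begin{itemize}
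\item[$(*)$] Let $f$ be a polynomial of degree at most $d$ in the $z_j$ with integer coefficients, and suppose $p^n\mid f^{\can}$. Then $\phi=p^{-n}f^{\can}\bmod p$ lies in $H^0(\overline Y,\cO(c_1(d+n)D))$, and its expansion at $x$ is $p^{-n}f|_{\mathfrak S}\bmod p$.
\end{itemize}
Here we take $c_1$ to be an integer. The same comparison, with coefficients in $W(k)$, shows that $Y_1^{\can}$ is the Zariski closure of $\mathfrak S$. The ring $\cO(\mathfrak S)$ remains a domain after any finite extension of $W(k)$, so $Y_1^{\can}$ is irreducible.

\textbf{Step 2: an auxiliary polynomial.} Suppose that $\dim Y_1^{\can}>e$. After renumbering, $z_1,\dots,z_{e+1}$ are algebraically independent on $Y_1^{\can}$. So $f^{\can}\neq0$ for every non-zero integer polynomial $f$ in these variables.

Let $d$ be large. There are at least $\exp(c_2d^{e+2})$ such polynomials of degree at most $d$ with coefficients in $[0,2^d]$. Filter the group of all integer polynomials of degree at most $d$ by the power of $p$ dividing $f^{\can}$. By $(*)$, the $j$-th graded piece has order at most $\exp(c_3(d+j)^e)$. So $f^{\can}$ takes at most $\exp(c_3n(d+n)^e)$ values modulo $p^n$. By the pigeonhole principle, there is a non-zero $f$ of degree at most $d$, with coefficients at most $2^d$ in absolute value, for which the exact power $p^n$ dividing $f^{\can}$ satisfies
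\begin{equation}\label{eq:n}
n\ \geq\ c_4\,d^{(e+2)/(e+1)}.
\end{equation}

\textbf{Step 3: vanishing at torsion points.} Let $r\geq1$. The points of $\mathfrak S[p^r](\Qpb)$ are algebraic points of $U$. By (\ref{sssec:MT}), (\ref{sssec:ST}) and the hypothesis on $\mathfrak S$, they are permuted by $\Gal(\Qb/F)$. They are isogenous to $x^{\can}$ by isogenies of degree $p^{2gr}$, so their Faltings heights are $O(r)$. By the comparison of the Faltings height with a Weil height \cite{Faltings}, the absolute logarithmic heights of their coordinates are $O(r)$ as well.

Let $\alpha\in\Qb$ be the value of $f$ at one of these points. Its height is at most $c_5dr$. Every conjugate of $\alpha$ over $F$ is a value of $f$ on $\mathfrak S$, so it is divisible by $p^n$ in $\Qpb$. If $\alpha\neq0$, the product formula shows that its height is at least $n\log p/[F:\Q]$. Hence $f$ vanishes on $\mathfrak S[p^r](\Qpb)$ for $r=\lfloor c_6n/d\rfloor$.

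\textbf{Step 4: conclusion.} The scheme $\mathfrak S[p^r]$ is flat over $W(k)$ with reduced generic fibre, so $p^{-n}f|_{\mathfrak S}$ vanishes on it. Reducing modulo $p$, we see that the non-zero function $\phi$ of $(*)$ lies in the ideal $(t_1^{p^r},\dots,t_e^{p^r})$. The multiplicity of an effective divisor at a smooth point is at most its degree in a projective embedding. Therefore
\[ p^r\ \leq\ c_7(d+n)\ \leq\ 2c_7n. \]
But (\ref{eq:n}) gives $r\geq c_8n^{1/(e+2)}-1$, and $n\ra\infty$ with $d$. This is a contradiction.

So $\dim Y_1^{\can}=e$. By construction, CM points are dense in $Y_1^{\can}$. It is therefore special, by the Andr\'e--Oort theorem for $\cA_g$ \cite{Tsimerman}; for canonical lifts this goes back to \cite{Moonen}. $\qed$

\subsection{Identification of the closure}
The complex points of the prime-to-$p$ Siegel tower are $G(\Z_{(p)})\backslash(\mathfrak H_g\times\sG)$, where $\mathfrak H_g$ is the Siegel space. The canonical lift commutes with the action of $\sG$. Let $x\in\cA_\infty(k)$ be ordinary, with $x^{\can}=[h,a]$. Replacing $(x,H)$ by $(xa^{-1},aHa^{-1})$, which only translates the orbit, we may assume $a=1$. Then $V_x=V$, and $T_x$ is a subtorus of $\GSp(V)$ through which $h$ factors.

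Let $\mathbf H$ be the smallest algebraic $\Q$-subgroup of $\GSp(V)$ with $T_x\subset\mathbf H$ and $H\subset\mathbf H(\A_f^p)$. It is connected. It is stable under the Cartan involution defined by $h$, so it is reductive. Put $X_{\mathbf H}=\mathbf H(\R)^\circ\cdot h$.

\begin{thm}\label{thm:ordinary}
Let $H\subset\sG$ be generated by one-parameter unipotent subgroups, and let $Z$ be as in Theorem \ref{thm:closure}. Then $\dim Z=\dim X_{\mathbf H}$, and $Z_K^{\can}$ is the image of $X_{\mathbf H}\times\{1\}$ for every $K$. Every irreducible component of the closure of $\pi_K(xH)$ is an irreducible component of the reduction of the image of $X_{\mathbf H}\times\{a\}$, for some $a\in\sG$.
\end{thm}

\textsc{Proof.} \textbf{Step 1.} The completions of the $\cA_K$ at $\pi_K(x)$ are all identified with $\mathfrak T_k$. The formal branches of $Z_K$ at $\pi_K(x)$ form a finite non-empty set, which decreases with $K$ and so is eventually constant. By Theorem \ref{thm:closure} (3), $T_x^1(\Z_{(p)})$ permutes this limiting set. By the Serre--Tate theorem it acts through its action on the $p$-divisible group, and its closure in $T^1_x(\Qp)$ is open \cite[Ch.~7]{PR}. So each branch in the limiting set is stable under an open subgroup of $T_x^1(\Qp)$.

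In particular, by (\ref{sssec:ST}), each such branch is stable under an open subgroup of $\Z_p^\times$ acting by scalars. Chai's rigidity theorem \cite{Chai08} says that a reduced irreducible closed formal subscheme of a formal torus over $k$ with this property is a formal subtorus. Its lift to $W(k)$ satisfies the hypothesis of Proposition \ref{prop:TL}. Hence $Z_K^{\can}$ is an irreducible special subvariety of dimension $\dim Z$, for every $K$.

So $Z_K^{\can}$ is the image of $X_1\times\{1\}$ for a special subdomain $X_1\subset\mathfrak H_g$ containing $h$. For each $K$ there are finitely many choices of $X_1$, one for each analytic branch, and the set of choices decreases with $K$. We fix one that works for all $K$. Let $\mathbf G_1$ be its generic Mumford--Tate group, so that $X_1=\mathbf G_1(\R)^\circ\cdot h$. Let $\mathbf N$ be the normalizer of $\mathbf G_1$ in $\GSp(V)$. Then $\mathbf N^\circ=\mathbf G_1\cdot\Cent(\mathbf G_1)^\circ$ is reductive, and $\mathbf N(\R)^\circ\cdot h=X_1$.

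\textbf{Step 2.} We claim that $\Gamma_Z\subset\mathbf N(\A_f^p)$. Let $\gamma\in\Gamma_Z$ and fix $K$. For $K'$ small, translation by $\gamma$ maps $Z_{K'}$ onto $Z_K$, hence $Z_{K'}^{\can}$ into $Z_K^{\can}$. So for each $y\in X_1$ there is $\delta\in G(\Z_{(p)})$ with $\delta y\in X_1$ and $\delta\gamma\in K$. There are only countably many $\delta$, so one of them works for all $y$. Then $\delta X_1=X_1$, and $\delta\in\mathbf N(\Q)$. Thus $\gamma\in\mathbf N(\Q)K$ for every $K$, which proves the claim.

\textbf{Step 3.} The group $T_x^1(\Z_{(p)})$ is Zariski dense in $T_x^1$, so Step 2 gives $T_x\subset\mathbf N$. By Theorem \ref{thm:closure} (1), $H\subset\Gamma_ZC$ for a compact set $C$. So each one-parameter unipotent subgroup of $H$ has bounded image in the $\Ql$-points of the affine variety $\mathbf N\backslash\GSp(V)$. A bounded polynomial map on $\Ql$ is constant, so $H\subset\mathbf N(\A_f^p)$. Hence $\mathbf H\subset\mathbf N$, and $X_{\mathbf H}\subset X_1$.

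On the other hand, the canonical lifts of the points of $xH$ are the points $[h,\gamma]$ with $\gamma\in H$. At level $K$ they lie on the image of the Shimura variety of $\mathbf H$, which is a finite union of special subvarieties of dimension $\dim X_{\mathbf H}$. Its reduction contains $Z_K$. So $\dim X_1=\dim Z\leq\dim X_{\mathbf H}$, and $X_1=X_{\mathbf H}$.

Finally, by Theorem \ref{thm:closure} (2), each component of the closure of $\pi_K(xH)$ is $(Za)_K$ for some $a\in\sG$. It lies in the reduction of the image of $X_{\mathbf H}\times\{a\}$, and has the same dimension. $\qed$

\begin{rem}
No hypothesis on $\mathbf H$ at $p$ is made, and $p=2$ is allowed. The group $H$ may be far smaller than $\mathbf H(\A_f^p)$. For instance, if the Lie algebra of a one-parameter group $H$ lies in no proper subspace of $\mathrm{Lie}\,\Sp(V_x)$ defined over $\Q$, then $\mathbf H=\GSp(V_x)$, and $xH$ is dense for every choice of the Frobenius torus.
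\end{rem}

\appendix

\section{A lemma on canonical lifts in families}

We prove here the growth estimate used in Proposition \ref{prop:TL}. It says that canonical lifts take values in the overconvergent Witt vectors of \cite{DLZ}. Let $U=\mathrm{Spec}\,R$, the generators $z_1,\dots,z_m$, and $Y$, $\overline Y$, $D$, $P$ be as in the proof of that proposition. For $\phi\in P$ and $b\geq0$, we write $\deg\phi\leq b$ if $\phi=0$ or $\mathrm{div}(\phi)+bD\geq0$, the divisor of $\phi$ being taken with rational coefficients.

\begin{lem}\label{lem:growth}
There is a constant $c$ with the following property. If $f$ is a polynomial of degree at most $d$ in the $z_j$ with integer coefficients, and $f^{\can}=\sum_np^n[\phi_n]$, then $\deg\phi_n\leq c(d+n)$ for all $n$.
\end{lem}

\textsc{Proof.} We first recall why $\varphi$ is overconvergent. Let $U'\ra U$ be the scheme of finite flat Lagrangian subgroups of the $p$-torsion for which the quotient again lies in $U$. The multiplicative subgroup gives a section modulo $p$. The map $U'\ra U$ is \'etale along this section, because that subgroup lifts uniquely. The weak completion $R^\dagger$ of $R\otimes\Z_p$ is henselian along $p$ \cite{Etesse}, so the section lifts to $R^\dagger$. Hence $\varphi(z_i)\in z_i^p+pR^\dagger$. This means that $\varphi(z_i)=\Phi_i(z)$, where
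\[ \Phi_i=z_i^p+\sum_{j\geq1}p^jQ_{ij},\qquad Q_{ij}\in\Z_p[z_1,\dots,z_m],\qquad\deg Q_{ij}\leq p+c_0j, \]
for some constant $c_0$.

Let $\bar z_i\in P$ be the image of $z_i$. Choose $a>0$ with $\deg\bar z_i\leq a$ for all $i$, and put $C=c_0a/p$. For $b\geq0$ define
\[ \mathfrak B_b=\Big\{\sum_np^n[\phi_n]\in W(P)\ :\ \deg\phi_n\leq b+Cn\ \text{ for all }n\Big\}. \]
We have $[\phi]+[\phi']=\sum_n p^n[S_n(\phi^{1/p^n},\phi'^{1/p^n})]$, with $S_n$ homogeneous of degree $p^n$. So $\mathfrak B_b$ is a $p$-adically closed $\Z_p$-submodule of $W(P)$. Moreover
\[ \mathfrak B_b\mathfrak B_{b'}\subset\mathfrak B_{b+b'},\qquad p\,\mathfrak B_{b+C}\subset\mathfrak B_b,\qquad\sigma^{-1}\mathfrak B_b\subset\mathfrak B_{b/p}. \]

Consider the map $w\mapsto\Phi(\sigma^{-1}w)$ on the set of lifts $w\in W(P)^m$ of $(\bar z_i)$. It is a $p$-adic contraction, since $\Phi_i\equiv z_i^p$ modulo $p$. Its fixed point is $(z_i^{\can})$. If $w\in\mathfrak B_a^m$, then
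\[ p^jQ_{ij}(\sigma^{-1}w)\ \in\ p^j\,\mathfrak B_{(p+c_0j)a/p}\ =\ p^j\,\mathfrak B_{a+Cj}\ \subset\ \mathfrak B_a, \]
and likewise $(\sigma^{-1}w_i)^p\in\mathfrak B_a$. So the map preserves the lifts lying in $\mathfrak B_a^m$. Iterating from $w=([\bar z_i])$, we get $z_i^{\can}\in\mathfrak B_a$. Hence $f^{\can}\in\mathfrak B_{ad}$, and the lemma holds with $c=\max(a,C)$. $\qed$

\end{document}
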